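\documentclass[11pt]{amsart}
\usepackage{amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand\R{\mathbb R}
\newcommand\e{\varepsilon}
\newcommand\ue{u^\e}
\newcommand\na{\nabla}
\newcommand\p{\partial}
\newcommand\cA{\mathcal A}
\newcommand\cL{\mathcal L}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\Lip}{Lip}

\begin{document}

\title[A Dini criterion for two phase problems]{A sharp Dini criterion for the two phase singular perturbation problems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study sign changing solutions of the combustion problem for the $p$-Laplacian, stationary or evolutionary, in a heterogeneous medium. If the diffusion matrix and the reaction rate are Dini continuous, we prove a Lipschitz estimate that is uniform in the width of the reaction layer. It holds for all $1<p<\infty$, in every dimension, with no a priori assumption on the gradient. The Dini condition is sharp. For $p\ne2$, $n\ge2$ and every concave modulus that is not Dini, there is a rate $c$ with this modulus for which bounded solutions of $\Delta_pu-u_t=c(x,t)\beta_\e(u)$ converge to a function with unbounded gradient. For the heat equation, in contrast, no continuity of $c$ is needed.
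\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

In flame propagation the reaction takes place in a thin layer, and a free boundary appears when the width of the layer tends to zero. If the solution changes sign, the limiting condition fixes only the difference of the $p$-th powers of the two slopes at the front. It does not prevent both slopes from being large. This paper asks how regular the medium must be for the slopes to stay bounded.

For a positive definite symmetric matrix $a$ and $1<p<\infty$ put $A(a,\xi)=\langle a\xi,\xi\rangle^{\frac{p-2}2}a\xi$, so that $\Div A(I,\na u)=\Delta_pu$. The model problem is
\begin{equation}\label{Pe}\tag{$\mathcal P_\e$}
\Div A(a(x,t),\na\ue)-\ue_t=c(x,t)\beta_\e(\ue)\quad\text{in }Q_1=B_1\times(-1,0],
\end{equation}
where
\begin{equation}\label{beta}
\beta_\e(s)=\frac1\e\beta\Big(\frac s\e\Big),\qquad 0\le\beta\in C_0^\infty(0,1),\qquad \int\beta=M>0.
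\end{equation}

\subsection{Known results}
Uniform estimates for nonnegative solutions go back to \cite{BCN}; see \cite{DPS,LO} for quasilinear operators. For sign changing solutions Caffarelli \cite{Caf} used his monotonicity formula to show that bounded solutions of
\begin{equation}\label{caff}
0\le\Delta u-u_t\le C\e^{-1}\chi_{\{0<u<\e\}}
\end{equation}
are Lipschitz in $x$, uniformly in $\e$. Caffarelli and Kenig \cite{CK} treated linear operators with variable coefficients, again with monotonicity formulas.

For $\Delta_p\ue=\beta_\e(\ue)$, Karakhanyan \cite{Kar} proved that a limit $u$ is locally Lipschitz provided $\na u$ satisfies an a priori BMO estimate. For the sharp interface problem, Lipschitz continuity is known for minimizers \cite{DK} and for viscosity solutions \cite{DS,FL}. Recently Nascimento, Sobral and Teixeira \cite{NST} obtained the uniform estimate for $F(D^2\ue)=\beta_\e(\ue)$ with $F$ uniformly elliptic. Pellegrino and Teixeira \cite{PT} proved a bound for the Laplacian which depends on the reaction only through its mass. In \cite{Kar,NST,PT} the equation is stationary and translation invariant.

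\subsection{Heuristic discussion}
Where the slope is a large number $\lambda$, the normalized reaction has the small mass $M\lambda^{-p}$. The solution should then be close to a planar front, and one can try to improve its flatness from one scale to the next. This is the strategy of De Silva and Savin \cite{DS}, which \cite{NST} adapted to diffuse layers.

A variation $\omega(r)$ of the medium at scale $r$ bends the front by an amount proportional to $\omega(r)$. For $p=2$, to first order, bending raises one slope at the expense of the other. For $p\neq 2$ the two phases have different diffusivities $|\na u^\pm|^{p-2}$, and a suitable bending raises both. The total gain is governed by $\sum_k\omega(2^{-k})$, which suggests that the Dini condition is the exact threshold.

The main obstacle to sufficiency is that an equation with Dini coefficients can neither be differentiated nor be tested pointwise with smooth barriers. We construct barriers in hodograph variables, in a Banach algebra adapted to $\omega$. This yields the flatness $\omega(r)$ at scale $r$ with no logarithmic loss.

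\subsection{Main results}
A \emph{modulus} is a bounded, continuous, concave, nondecreasing function $\omega\not\equiv0$ on $[0,\infty)$ with $\omega(0)=0$. It is \emph{Dini} if $\int_0^1\omega(r)\,dr/r<\infty$. We write $z=(x,t)\in\R^n\times\R$ and $|z|=\max\{|x|,|t|^{1/2}\}$. We consider the more general equation
\begin{equation}\label{E}
u_t-\Div A(a(z),\na u)+b(z,u)=f(z),
\end{equation}
where $f\in L^\infty$ and
\begin{equation}\label{H}
\begin{aligned}
&\Lambda^{-1}I\le a(z)\le\Lambda I, &&|a(z)-a(z')|\le\omega(|z-z'|),\\
&|b(z,s)|\le\gamma(s), &&|b(z,s)-b(z',s)|\le\omega(|z-z'|)\gamma(s),\qquad\gamma\in L^1(\R).
\end{aligned}
\end{equation}
We assume that $\gamma$ and $b(z,\cdot)$ are bounded and Lipschitz, uniformly in $z$. No estimate depends on these last bounds.

\begin{thm}\label{thm-A}
Let $n\ge1$, $1<p<\infty$, and let \eqref{H} hold with a Dini modulus $\omega$. Let $u$ be a bounded weak solution of \eqref{E} in $Q_1$ and $K=\osc_{Q_1}u$. Then
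\[
|u(x,t)-u(y,s)|\le\lambda|x-y|+\lambda^{p/2}|t-s|^{1/2}\quad\text{in }B_{1/2}\times(-\tfrac14,0],
\]
where
\[
\lambda=C(n,p,\Lambda,\omega)\Big(\|\gamma\|_{L^1}^{1/p}+K+K^{2/p}+(K\|f\|_\infty)^{1/p}\Big).
\]
\end{thm}

The theorem applies to \eqref{Pe}, uniformly in $\e$, whenever $a$ and $c$ are Dini continuous. For time independent solutions with $a=I$ and $c=1$ it contains \cite[Theorem 1.1]{Kar} without the BMO hypothesis. Our second result is the converse.

\begin{thm}\label{thm-B}
Let $n\ge2$, $1<p<\infty$, $p\ne2$, let $\beta$ satisfy \eqref{beta}, and let $\omega$ be a modulus which is not Dini. There are a positive function $c$ on $\overline{Q_1}$ with $|c(z)-c(z')|\le\omega(|z-z'|)$, and uniformly bounded solutions of
\[
\Delta_p\ue-\ue_t=c(x,t)\beta_\e(\ue)\quad\text{in }Q_1,\qquad0<\e<1,
\]
which converge locally uniformly in $B_1\times(-1,0)$, as $\e\to0$, to a function whose spatial gradient is unbounded near the origin.
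\end{thm}

Thus, for $n\ge2$ and $p\ne2$, \emph{the uniform Lipschitz estimate for \eqref{Pe} holds in all media with modulus $\omega$ if and only if $\omega$ is Dini}. In particular, Caffarelli's theorem on \eqref{caff} fails for the $p$-Laplacian for every $p\ne2$. Our example depends on time, and we do not claim that the condition on $c$ is necessary for stationary solutions. Mere continuity of $a$ is insufficient even for linear elliptic equations without reaction \cite{JMV}.

Section \ref{sec:tools} collects the tools, and Section \ref{sec:bar} constructs the barriers. Section \ref{sec:visc} identifies the limits of solutions with vanishing reaction. Linear growth is established in Section \ref{sec:flat}. Theorems \ref{thm-A} and \ref{thm-B} are proved in Sections \ref{sec:A} and \ref{sec:B}.

\section*{Notation}
We put $Q_r(z_0)=B_r(x_0)\times(t_0-r^2,t_0]$, $Q_r=Q_r(0)$ and $rz=(rx,r^2t)$. The parabolic boundary is $\p_pQ$. The operators $\na$, $D^2$, $\Div$ act on the space variables, $y=(y',y_n)$, and $\na'=\na_{y'}$. Subscripts $t,n,i,l$ on scalar functions denote derivatives, unless they index a sequence. The seminorm $\Lip$ refers to the distance $|z-z'|$. For $\xi\ne0$ the linearized operator is $\cL_{a,\xi}=\p_t-\tr(D_\xi A(a,\xi)D^2)$. A \emph{parabolic polynomial} has the form $q\cdot x+\langle Xx,x\rangle+\tau t$.

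\section{Preliminaries and tools: Scaling, profiles and the hodograph transform}\label{sec:tools}

\begin{defn}
A subsolution of \eqref{E} is a continuous function $u$ with $\na u\in L^p_{loc}$ which satisfies \eqref{E} with $\le$ in the sense of distributions. Supersolutions and solutions are defined accordingly.
\end{defn}

The change $u\mapsto-u$ preserves our class of equations and exchanges sub- and supersolutions.

\subsection{Standard estimates}
The following facts hold for all $1<p<\infty$.
\begin{itemize}
\item[(F1)] A bounded weak solution of $u_t-\Div A(a(z),\na u)=g\in L^\infty$ in $Q_1$ is H\"older continuous in $Q_{1/2}$, with bounds depending only on $n,p,\Lambda,\|u\|_\infty,\|g\|_\infty$ \cite[Chapters III, IV]{DB}, \cite{LSU}.
\item[(F2)] A bounded solution of $u_t=\Delta_pu$ in $Q_1$ satisfies $\|\na u\|_{C^\alpha(Q_{1/2})}\le C$, where $\alpha>0$ and $C$ depend only on $n,p,\|u\|_\infty$. See \cite[Theorem 1.1]{IJS} together with \cite{JLM}, or \cite{BDGLS}.
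\item[(F3)] If $a$ is constant and $f=0$, then \eqref{E} has a solution in $C(\overline{Q_R})$ with any prescribed continuous values on $\p_pQ_R$. This follows from monotone operator theory and the boundary estimates in \cite[Chapters III, IV]{DB}; see also \cite{KL}.
\item[(F4)] There is $R_0=R_0(n,p,\Lambda)$ with the following property. If $U\ge0$ is a bounded supersolution of $U_t=\Div A(a(z),\na U)$ in $B_{R_0}\times[-\tau,0]$, $\tau\le1$, and $U(\cdot,-\tau)\ge\frac12$, then $U(0)\ge\frac14$. This is De Giorgi's lemma with initial data \cite[Chapter 3, \S4]{DGV}.
\item[(F5)] Let $u,V\in C(\overline Q)$ be a sub- and a supersolution of \eqref{E} in a cylinder $Q$. If $u<V$ on $\p_pQ$, then $u\le V$ in $Q$. Indeed, test with $(u-V)^+$ and use the monotonicity of $A$, the Lipschitz continuity of $b$, and Gronwall's lemma.
\end{itemize}

\subsection{Scaling}
If $\omega$ is a Dini modulus, then $\sup_{\lambda\ge1}\lambda^{-1/2}\omega(\lambda r)$ is a majorant of $\omega$. It is bounded by $\sum_{i\ge0}2^{-i/2}\omega(2^{i+1}r)$, so it satisfies the Dini condition too. In Sections \ref{sec:tools}--\ref{sec:A} we therefore replace concavity by the assumption that
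\[
\omega(r)>0\text{ is nondecreasing and }\omega(r)/\sqrt r\text{ is nonincreasing for }r>0.
\]
We may also assume $\gamma\not\equiv0$. The \emph{size} of equation \eqref{E} is the number
\[
\|\gamma\|_{L^1}+\sum_{k\ge0}\omega(2^{-k})+\|f\|_\infty .
\]
For $H,\ell>0$ the function
\begin{equation}\label{scale}
\tilde u(x,t)=\frac{u(x_0+\ell x,t_0+Tt)-u(z_0)}H,\qquad T=H^{2-p}\ell^p,
\end{equation}
solves an equation of the same class, with the same $\Lambda$ and
\begin{equation}\label{data}
\begin{aligned}
&\tilde\gamma(s)=\tfrac TH\gamma(u(z_0)+Hs),&&\|\tilde\gamma\|_{L^1}=(\ell/H)^p\|\gamma\|_{L^1},\\
&\tilde\omega(r)=\omega(\max\{\ell,\sqrt T\}r),&&\|\tilde f\|_\infty\le\tfrac TH\|f\|_\infty.
\end{aligned}
\end{equation}
The case $H=\ell=r\le1$ is the \emph{zoom} at $z_0$ with radius $r$. It does not increase the size.

\subsection{Planar profiles}
Put $\kappa(z,\xi)=\frac{p-1}p\langle a(z)\xi,\xi\rangle^{p/2}$. If $\Phi(U(x))=\xi\cdot x$, then $\Div A(a(z_0),\na U)=\kappa(z_0,\xi)\,((\Phi')^{-p})'(U)$.

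\begin{defn}
A function $\Phi\in C^2(\R)$ with $\Phi(0)=0$ and $\Phi'>0$ is an $\eta$-profile of slope $\xi$ if
\[
\big|\kappa(z,\xi)((\Phi')^{-p})'(s)-b(z,s)\big|\le\eta\gamma(s)\quad\text{for all }z,s.
\]
\end{defn}

Under a zoom, $\Phi$ becomes the $\eta$-profile $\tilde\Phi(s)=(\Phi(u(z_0)+rs)-\Phi(u(z_0)))/r$. The deviation $w=\Phi(u)-\xi\cdot x$ becomes $(w(z_0+rz)-w(z_0))/r$.

For an equation of small size in $Q_1$ and $\xi$ in a compact subset of $\R^n\setminus\{0\}$, define
\[
\Phi_\xi(s)=\int_0^s\Big(1+\frac1{\kappa(0,\xi)}\int_0^\tau b(0,\sigma)\,d\sigma\Big)^{-1/p}d\tau.
\]
This is a $C\omega(1)$-profile of slope $\xi$, and
\begin{equation}\label{Phi}
|\Phi_\xi'-1|\le C\|\gamma\|_{L^1},\qquad|\Phi_\xi(s)-\Phi_{\xi'}(s)|\le C\|\gamma\|_{L^1}|\xi-\xi'||s|.
\end{equation}
When $u(0)=0$, the construction of $\Phi_\xi$ commutes with zooms at the origin.

\subsection{The hodograph transform}
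As in \cite{KN}, we describe a function $V$ that increases in $x_n$ by its level sets: $V(y',h(y,t),t)=y_n$, with $h_n>0$. Then $\na V=\zeta(\na h)$, where $\zeta(q)=(-q',1)/q_n$. For smooth $h$ and a smooth vector field $F=(F',F^n)$, the chain rule gives
\begin{equation}\label{piola}
h_n(V_t-\Div_xF)=-h_t+\Div_y\big(-h_nF',\,F'\cdot\na'h-F^n\big).
\end{equation}
Put $\cA(a,q)=(-q_nF',F'\cdot q'-F^n)$ with $F=A(a,\zeta(q))$. Then
\begin{equation}\label{hod}
h_n\big(V_t-\Div_xA(a,\na V)\big)=-h_t+\Div_y\cA(a,\na h),
\end{equation}
where $a$ is evaluated at $(y',h,t)$. This remains true if $a,h,\na h$ are merely continuous and the distribution on the right is a continuous function. To see it, mollify $h$ and $\cA(a,\na h)$, apply \eqref{piola}, and pass to the locally uniform limit.

The map $\cA$ is real analytic for $a>0$, $q_n>0$. With $J=\p y/\p x$ we have $D^2V=-h_n^{-1}J^TD^2h\,J$. So by \eqref{hod} the symmetric part of $D_q\cA$ is $J\,D_\xi A\,J^T$. It is positive definite, and at $q=e_n$ it equals $D_\xi A(a,e_n)$.

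\section{Barriers for Dini coefficients}\label{sec:bar}

The next proposition replaces the pointwise use of test functions.

\begin{prop}\label{prop-bar}
For every $N\ge1$ there is $\delta=\delta(N,n,p,\Lambda)>0$ such that the following cannot all hold with $0<\eta\le\delta$:
\begin{itemize}
\item[(i)] $u\in C(\overline{Q_1})$ is a subsolution of an equation of size at most $\delta$, $u(0)=0$, and $\omega(1)+\|f\|_\infty\le\delta\eta$;
\item[(ii)] $1/N\le|\xi|\le N$, and $\Phi$ is an $\eta$-profile of slope $\xi$ with $|\Phi'-1|\le\delta$;
\item[(iii)] $P$ is a parabolic polynomial with coefficients bounded by $N$, and $\cL_{a(0),\xi}P\ge1/N$;
\item[(iv)] $\Phi(u)-\xi\cdot x\le\eta(P+\delta)$ in $Q_1$.
\end{itemize}
\end{prop}

Suppose that (i)--(iv) hold. In this section constants depend only on $N,n,p,\Lambda$. We rotate the coordinates, divide $u$ by $|\xi|$, and multiply $a$ by $|\xi|^{2(p-2)/p}$. This changes the hypotheses only by constant factors, so we may assume $\xi=e_n$. Write $S=D_\xi A(a(0),e_n)$ and $\cL=\p_t-\tr(SD^2)$. We extend $a$ and $b$ to all $z\in\R^{n+1}$ by composing with the nearest point projection onto $\overline{Q_1}$.

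\subsection{A tangential estimate}
Let $\Delta_k$, $k\ge0$, be the parabolic Littlewood--Paley projections in the variables $(y',t)$. In the dual variables $(\theta,\varsigma)$, the symbol of $\Delta_k$ is supported where $(|\theta|^4+\varsigma^2)^{1/4}$ lies in $[2^{k-1},2^{k+1}]$, or in $[0,2]$ if $k=0$. Set
\[
\mu_k=\eta2^{-k/2}+\delta^{-1/2}\omega(2^{-k}),\qquad\sigma=\sum_{k\ge0}\mu_k .
\]
Then $\mu_{k+1}\le\mu_k\le\sqrt2\mu_{k+1}$, $\eta\le\mu_0\le C\eta$ and $\sigma\le C\sqrt\delta$. For bounded continuous $g(y',t)$ let
\[
\|g\|=\sup_k\mu_k^{-1}\|\Delta_kg\|_\infty,\qquad\text{so that }\|g\|_\infty\le\sigma\|g\|.
\]
For a function of $(y,t)$, let $\|g\|_{y_n}$ be this norm on the slice at height $y_n$. Let $Y$ be the Banach space of functions $\psi$ on $\R^{n+1}$ such that $\psi,\na\psi$ are bounded and continuous and
\[
\|\psi\|_Y=\sup_k\mu_k^{-1}\big(2^k\|\Delta_k\psi\|_\infty+\|\Delta_k\na\psi\|_\infty\big)<\infty .
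\]
Summing over $k$, and using Bernstein's inequality $\|\p_t\Delta_k\psi\|_\infty\le C4^k\|\Delta_k\psi\|_\infty$, we find that $\|\psi\|_Y\le1$ implies
\begin{equation}\label{Y}
|\psi|\le C\eta,\qquad|\na\psi|\le\sigma,\qquad|\psi(y,t)-\psi(y,t')|\le C\eta|t-t'|^{1/2}.
\end{equation}

Part (i) below is a paraproduct estimate. Part (ii) is a partial Schauder estimate in the spirit of \cite{DoK}.

\begin{lem}\label{lem-lin}
{\rm(i)} $\|g\tilde g\|\le C\sigma\|g\|\|\tilde g\|$.

{\rm(ii)} There is a linear solution operator $(G,R)\mapsto\psi$ for the equation $(\cL+1)\psi=\Div G+R$, with $G,R$ bounded and continuous, such that
\[
\|\psi\|_Y\le C\sup_{y_n}\|G\|_{y_n}+C\int_\R\|R\|_{y_n}\,dy_n
\]
whenever the right hand side is finite.
\end{lem}

\begin{proof}
(i) If $l\le i$, then $\Delta_k(\Delta_ig\,\Delta_l\tilde g)$ vanishes unless $|i-k|\le3$, or $i>k+3$ and $l\ge i-3$. The terms with $l>i$ are symmetric. Since $\mu_i$ is nonincreasing,
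\[
\|\Delta_k(g\tilde g)\|_\infty\le C\Big(\mu_k\sigma+\sum_{i\ge k}\mu_i^2\Big)\|g\|\|\tilde g\|\le C\sigma\mu_k\|g\|\|\tilde g\|.
\]

(ii) The Fourier transform in $(y',t)$ turns $\cL+1$ into $S_{nn}[m^2-(\p_n+i\nu\cdot\theta)^2]$. Here $\nu=(S_{ln}/S_{nn})_{l<n}$ and $S_{nn}m^2=1+i\varsigma+q(\theta)$, where $q$ is a positive definite quadratic form. We choose $\operatorname{Re}m>0$. A fundamental solution is given by
\[
\widehat\Gamma=(2S_{nn}m)^{-1}\exp(-i\nu\cdot\theta\,y_n-m|y_n|).
\]
Let $\Gamma_k=\sum_{|l-k|\le1}\Delta_l\Gamma$. On the support of $\widehat\Gamma_k$ we have $\operatorname{Re}m\simeq|m|\simeq2^k$, and all derivatives of $2^{-k}m$ with respect to $(2^{-k}\theta,4^{-k}\varsigma)$ are bounded. Hence
\[
\|\p_y^\alpha\Gamma_k(\cdot,y_n,\cdot)\|_{L^1(dy'dt)}\le C2^{k(|\alpha|-1)}e^{-2^k|y_n|/C},\qquad|\alpha|\le2,\quad y_n\ne0.
\]
In addition, $\p_n^2\Gamma_k$ contains a measure on $\{y_n=0\}$ of total variation at most $C$. Therefore $\psi_k=\Gamma_k*(\Div\Delta_kG+\Delta_kR)$ satisfies
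\[
2^k\|\psi_k\|_\infty+\|\na\psi_k\|_\infty\le C\|\Delta_kG\|_\infty+C\int\|\Delta_kR(\cdot,y_n,\cdot)\|_\infty dy_n.
\]
The sum $\psi=\sum_k\psi_k$ solves the equation, and $\Delta_k\psi=\psi_k$.
\end{proof}

\subsection{Proof of Proposition \ref{prop-bar}}
Step 1) Fix $c_0>0$ so small that $\tilde P=P+c_0(|x|^2-t-\frac12)$ satisfies $\cL\tilde P\ge c_0$. Let $\varphi$ be the product of $\tilde P$ and a fixed cutoff function equal to $1$ on $\{|z|\le4\}$. Then $\|\eta\varphi\|_Y\le C$. We look for a barrier $V$ with hodograph transform
\[
h=\Phi(y_n)+v,\qquad v=\psi-\eta\varphi,\qquad\|\psi\|_Y\le1.
\]
Put $b_0=\kappa(0,e_n)((\Phi')^{-p})'$. By \eqref{hod}, $\Div\cA(a(0),\Phi'e_n)=-b_0\Phi'$. Given a function $\bar v$, let $\bar z=(y',\Phi(y_n)+\bar v(y,t),t)$ and
\begin{align*}
G&=\cA(a(\bar z),\Phi'e_n+\na v)-\cA(a(0),\Phi'e_n)-D_q\cA(a(0),e_n)\na v,\\
R&=(b(\bar z,y_n)-b_0(y_n))(\Phi'+v_n)+b_0(y_n)v_n .
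\end{align*}
We shall solve
\begin{equation}\label{fp}
(\cL+1)\psi=\Div G+R,\qquad\bar v=v .
\end{equation}
Once this is done, \eqref{hod} gives
\begin{equation}\label{res}
h_n\big(V_t-\Div A(a,\na V)+b(z,V)\big)=-\cL v+\Div G+R=\eta\cL\varphi+\psi .
\end{equation}

Step 2) Fix $\bar v$ in $\mathcal K=\{\bar v:|\bar v|\le1,\ \Lip\bar v\le1\}$. On each slice the map $(y',t)\mapsto\bar z$ is $2$-Lipschitz. The kernels of $\Delta_k$, $k\ge1$, have mean zero. Hence \eqref{H} and (ii) give
\[
\|a(\bar z)-a(0)\|_{y_n}\le C\sqrt\delta,\qquad\|b(\bar z,y_n)-b_0(y_n)\|_{y_n}\le C\gamma(y_n),\qquad|b_0|\le C\gamma .
\]
On a slice $\Phi'$ is constant, and we expand $G$ in a power series in $(a(\bar z)-a(0),\na v)$. There is no constant term, and the coefficient of $\na v$ is $O(\delta)$. By Lemma \ref{lem-lin}(i), the terms of degree $d\ge2$ have norm, and Lipschitz constant with respect to $\psi$, at most $C^d\sigma^{d-1}$. So on the unit ball of $Y$, for small $\delta$,
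\begin{equation}\label{GR}
\|G\|_{y_n}\le C\sqrt\delta,\qquad\|R\|_{y_n}\le C\gamma(y_n),
\end{equation}
and the same bounds hold for the Lipschitz constants of $G$ and $R$ with respect to $\psi$. Recall that $\int\gamma\le C\delta$. By Lemma \ref{lem-lin}(ii) and the contraction principle, the first equation in \eqref{fp} has a solution $\psi=\psi[\bar v]$ with $\|\psi\|_Y\le C\sqrt\delta$.

Step 3) By \eqref{Y}, the map $\bar v\mapsto\psi[\bar v]-\eta\varphi$ sends $\mathcal K$ into itself. The set $\mathcal K$ is convex, and compact for locally uniform convergence. On $\mathcal K$ this convergence agrees with pointwise convergence.

To check that the map is continuous, let $\bar v_j\to\bar v$. The Picard iterates of Step 2, started at $0$, converge uniformly with respect to $\bar v$. It is thus enough to show that each iterate and its gradient converge pointwise as $j\to\infty$. If this holds for one iterate, then the corresponding $G,R$ converge pointwise. By dominated convergence so do the blocks $\psi_k,\na\psi_k$ of the next iterate. By \eqref{GR} these blocks are bounded by $C\mu_k$, so their sums converge as well. The Schauder--Tychonoff theorem now gives a solution of \eqref{fp}.

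Step 4) We have $|\na h-e_n|\le C\sqrt\delta$ and $|\psi|\le C\sqrt\delta\,\eta$. So $V$ is well defined, and $|y-x|\le C\delta$ on $\overline{Q_1}$. For small $\delta$, \eqref{res} shows that
\[
V_t-\Div A(a,\na V)+b(z,V)\ge c_0\eta/4\ge f\quad\text{in }Q_1 .
\]
Moreover $\Phi(V)-x_n=-v(y,t)$, whence $|\Phi(V)-x_n-\eta\tilde P(x,t)|\le C\sqrt\delta\,\eta$ in $\overline{Q_1}$. On $\p_pQ_1$ we have $\tilde P\ge P+c_0/2$, so $u<V$ there by (iv). But $\tilde P(0)=-c_0/2$ gives $V(0)<0=u(0)$. This contradicts (F5). \qed

\section{Viscosity solutions and blow-up limits}\label{sec:visc}

A sequence of equations \eqref{E}, with data $a_j,b_j,f_j,\gamma_j,\omega_j$ and fixed $\Lambda$, is \emph{vanishing} if the sizes $\delta_j$ tend to $0$. Passing to a subsequence, we always assume that $a_j$ converges locally uniformly to a constant matrix $a_\infty$. In this section $u_j$ are subsolutions or solutions of a vanishing sequence.

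\subsection{Test functions with nonzero gradient}

\begin{lem}\label{lem-T}
Let $\varphi$ be smooth, $z_j\to z_0$ and $\na\varphi(z_0)\ne0$. Suppose that $u_j$ are subsolutions and that $u_j-\varphi$ attains its maximum over $Q_r(z_j)$ at $z_j$, for a fixed $r>0$. Then $\varphi_t\le\Div A(a_\infty,\na\varphi)$ at $z_0$.
\end{lem}

\begin{proof}
Suppose not, and zoom at $z_j$ with radius $\eta<r$. Then $\tilde u_j\le\xi_j\cdot x+\eta P_j+C\eta^2$ in $Q_1$, where $\xi_j=\na\varphi(z_j)$ and $P_j=\varphi_t(z_j)t+\frac12\langle D^2\varphi(z_j)x,x\rangle$. For large $j$ these obey the bounds of Proposition \ref{prop-bar} with a fixed $N$. Fix $\eta\le\delta$ with $C\eta\le\delta/2$. By \eqref{Phi}, conditions (i)--(iv) hold with $\Phi=\Phi_{\xi_j}$ for large $j$, a contradiction.
\end{proof}

\begin{lem}\label{lem-L}
Let $u_j$ be solutions in $Q_R$, $\xi_j\to\xi\ne0$, $\eta_j\to0$ and $\omega_j(1)+\|f_j\|_\infty=o(\eta_j)$. Let $\Phi_j$ be $\eta_j$-profiles of slope $\xi_j$ with $\Phi_j'\to1$ uniformly. If $(\Phi_j(u_j)-\xi_j\cdot x)/\eta_j\to w$ uniformly, then $\cL_{a_\infty,\xi}w=0$.
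\end{lem}

\begin{proof}
Suppose $w$ is not a viscosity subsolution. Then there are $z_0$, a small $r$, and a parabolic polynomial $P$ with $\cL_{a_\infty,\xi}P>0$ such that $w(z_0+rz)-w(z_0)\le rP(z)$ in $Q_1$. For large $j$, the zoom of $u_j$ at $z_0$ with radius $r$ contradicts Proposition \ref{prop-bar} with $\eta=\eta_j$. By symmetry $w$ is also a supersolution, and hence a classical solution.
\end{proof}

\subsection{Test functions with zero gradient}
At critical points we use very flat test functions, as in \cite{OS,JLM}. Fix an even integer $m$ with
\begin{equation}\label{m}
(m-1)\min\{1,p-1\}>1 .
\end{equation}

\begin{lem}\label{lem-Z}
Let the subsolutions $u_j$ converge uniformly to $u$ near $z_0$. If $u-C_0|x-x_0|^m-\phi(t)$ has a local maximum at $z_0$, where $C_0\ge0$ and $\phi$ is smooth, then $\phi'(t_0)\le0$.
\end{lem}

\begin{proof}
Assume $z_0=0$, $u(0)=0$ and $\sigma:=\phi'(0)/2>0$. Put $W=(C_0+1)|x|^m$. For small $r$, the origin is the only maximum point of $u-\sigma t-W$ on $\overline{Q_r}$.

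Step 1) We change the dependent variable. Let $\mathcal M$ be the uncentered maximal operator on $\R$. It is of weak type $(1,1)$ with constant $2$. Put
\[
g_j=1+\delta_j^{-1/2}\gamma_j,\qquad\Psi_j(s)=\int_0^s\frac{d\tau}{\mathcal Mg_j(\tau)} .
\]
The function $\mathcal Mg_j\ge1$ is bounded and Lipschitz, and
\begin{equation}\label{weak}
|\{\mathcal Mg_j>1+\lambda\}|\le2\delta_j^{1/2}/\lambda .
\end{equation}
So $\Psi_j(s)\to s$ locally uniformly, and $\Psi_j(u_j)-\sigma t-W$ attains its maximum over $\overline{Q_r}$ at points $z_j=(x_j,t_j)\to0$. Let $s_j=u_j(z_j)$. For $H>0$ let
\[
q=q_j(H)=\min_{|s-s_j|\le H}\mathcal Mg_j(s),\qquad\tilde\Psi(s)=\frac qH\big(\Psi_j(s_j+Hs)-\Psi_j(s_j)\big).
\]
We claim that for large $j$
\begin{equation}\label{q}
(q-1)H\le1,\qquad\int_{s_j-H}^{s_j+H}\gamma_j\le2\delta_j^{1/2}qH,\qquad\tilde\Psi'\le1\text{ on }[-1,1],\qquad\tilde\Psi(1)\ge\tfrac1{32}.
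\end{equation}
The first inequality follows from \eqref{weak}, and the next two from the definition of $q$. For the last one we argue as in \cite{CR}. An interval of length at least $H$ which meets $[s_j-H,s_j+H]$ has $g_j$-average at most $3q$. The shorter ones lie in $[s_j-2H,s_j+2H]$, over which $\int g_j\le4qH$. By the weak type inequality, $\mathcal Mg_j\le16q$ on at least half of $[s_j,s_j+H]$. This proves \eqref{q}.

Step 2) Let $N\ge2$ be a constant, to be fixed in Step 4 in terms of $n,p,\Lambda$. Rescale $u_j$ at $z_j$ by \eqref{scale}, with $T=NH/(\sigma q)$ and $\ell^p=TH^{p-2}$. The maximality of $z_j$ reads
\begin{equation}\label{max}
\tilde\Psi(\tilde u)\le E:=Nt+\frac qH\big(W(x_j+\ell x)-W(x_j)\big).
\end{equation}
Put $v=\max\{\tilde u,-1\}$. Then $v(0)=0$, and by \eqref{q}
\begin{equation}\label{v}
v\le1\ \text{ where }E<\tfrac1{32},\qquad v\le\max\{E,-1\}\ \text{ where }E\le0 .
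\end{equation}
Since $\tilde\gamma\ge0$, the truncation $v$ satisfies
\begin{equation}\label{vsub}
v_t-\Div A(\tilde a,\na v)\le\tilde\gamma(v)+N\delta_j/\sigma,\qquad\tilde\gamma(s)=\frac N{\sigma q}\gamma_j(s_j+Hs).
\end{equation}

Step 3) We show that $x_j\ne0$ for large $j$. Suppose $x_j=0$, fix $j$, and let $H\to0$. Then $q\to\mathcal Mg_j(s_j)\ge\delta_j^{-1/2}\gamma_j(s_j)$ and $\tilde\Psi(s)\to s$ locally uniformly. Also $\ell^m=o(H)$ by \eqref{m}. Thus \eqref{max} gives $v\le Nt+\frac18$ in $B_{R_0}\times[-1/N,0]$ for small $H$. There the right hand side of \eqref{vsub} is at most $N(\delta_j^{1/2}+\delta_j+o(1))/\sigma\le N/2$. Now (F4) applies to $U=\frac18+\frac N2t-v$ and contradicts $U(0)=\frac18$.

Step 4) Let $d=|\na W(x_j)|>0$. Since $q_j(H)$ is continuous, bounded and at least $1$, we can choose $H$ so that
\[
H=64^p(N/\sigma)q^{p-1}d^p,\qquad\text{that is,}\qquad q\ell d/H=\tfrac1{64}.
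\]
By \eqref{q}, either $q\le2$ or $qH\le2$. In both cases $qd\le C$. Hence $\ell=Cq^{p-2}d^{p-1}\le Cd^{\min\{1,p-1\}}$, which is $o(|x_j|)$ by \eqref{m}. Also $T=C\ell d\to0$. After a rotation we obtain
\[
E=Nt+x_n/64+o(1)\quad\text{uniformly in }\overline{Q_1}.
\]
In particular $|v|\le1$ in $Q_1$. By \eqref{q}, $\int_{-1}^1\tilde\gamma\le2N\delta_j^{1/2}/\sigma$. Cutting off $\tilde\gamma$ outside $[-1,1]$, we see that the functions $v=v_j$ are subsolutions of a vanishing sequence.

On $D=\overline{B_1}\times[-2/N,0]$ consider
\[
\varphi=\theta\big(e^{\lambda(x_n+2|x'|^2)}-2\big)+Nt/4,\qquad\theta=2^{-9},\quad\theta e^\lambda=3 .
\]
Its gradient does not vanish and does not depend on $N$. Fix $N$ so large that $\varphi_t>\Div A(a,\na\varphi)$ on $D$ for all constant $a$ with $\Lambda^{-1}I\le a\le\Lambda I$. Note that $\varphi\ge Nt/4-2\theta>-\frac34$. By \eqref{v}, for large $j$:
\begin{itemize}
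\item if $t=-2/N$, then $v_j=-1$;
\item if $|x|=1$ and $x_n\le-\frac12$, then $v_j\le\max\{Nt-3\theta,-1\}$;
\item if $|x|=1$ and $x_n\ge-\frac12$, then $x_n+2|x'|^2\ge1$, so $\varphi>2$.
\end{itemize}
These bounds come from the uniformly convergent functions $E$. Thus $v_j<\varphi$ in a neighborhood of $\p_pD$ that does not depend on $j$. On the other hand $(v_j-\varphi)(0)=\theta>0$. So the maximum points of $v_j-\varphi$ stay away from $\p_pD$, which contradicts Lemma \ref{lem-T}.
\end{proof}

\subsection{Compactness}
The following condition provides compactness. It is preserved by zooms, and it will be removed in Section \ref{sec:A}.

\begin{defn}
A solution is tame if $|u(z)-u(z')|\le2^{p+1}|z-z'|+1/\|\gamma\|_\infty$ for all $z,z'$ in its domain.
\end{defn}

\begin{prop}\label{prop-comp}
Let $u_j$ be tame solutions of a vanishing sequence in $Q_{R_j}$, where $R_j\to\infty$. Assume $u_j(0)=0$ and $|u_j(z)|\le C(1+|z|)$. Then a subsequence converges locally uniformly in $\{t\le0\}$ to a function $\xi\cdot x$.
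\end{prop}

\begin{proof}
If $\|\gamma_j\|_\infty$ stays bounded, (F1) gives equicontinuity. Otherwise tameness gives $|u_j(z)-u_j(z')|\le2^{p+1}|z-z'|+o(1)$ along a subsequence. In both cases a subsequence converges locally uniformly to a continuous function $u$.

Fix $R$. By (F3), let $g$ solve $g_t=\Div A(a_\infty,\na g)$ in $Q_R$ with $g=u$ on $\p_pQ_R$. By Lemma \ref{lem-T}, $u$ satisfies the viscosity inequalities of this equation for test functions with nonzero gradient. Lemma \ref{lem-Z} applies to $\pm u$. The same is true for $g$, viewed as a constant sequence.

Suppose $\sup(u-g)>0$. For small $\nu>0$ and large $i$, the function
\[
u(x,t)-g(y,s)-i|x-y|^m-i(t-s)^2-\nu/|t|
\]
attains its maximum at a pair of interior points. If $x=y$ there, Lemma \ref{lem-Z} gives $2i(t-s)+\nu/t^2\le0\le2i(t-s)$, which is absurd. If $x\ne y$, the theorem on sums \cite[Theorem 3.2]{CIL} gives $\xi\ne0$ and matrices $X\le X'$ with
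\[
2i(t-s)+\nu/t^2\le\tr(D_\xi A(a_\infty,\xi)X)\le\tr(D_\xi A(a_\infty,\xi)X')\le2i(t-s),
\]
which is also absurd. So $u\le g$, and by symmetry $u=g$.

After a linear change of $x$, $u$ is therefore a weak solution of $u_t=\Delta_pu$ in $\{t\le0\}$. Apply (F2) to $u(Rz)/R$ and let $R\to\infty$. It follows that $\na u$ is constant, and then $u_t=0$.
\end{proof}

\section{Dyadic scaling: From flatness to linear growth}\label{sec:flat}

\subsection{Improvement of flatness}
We follow the compactness scheme of \cite{Sav}. In place of a Harnack inequality we use a blow-up argument of the type introduced in \cite{Sim}.

\begin{lem}\label{lem-H}
Let $u_j$ be tame solutions of a vanishing sequence in $Q_1$. Let $\frac12\le|\xi_j|\le2$, $\xi_j\to\xi$, $\eta_j\to0$ and $\omega_j(1)+\|f_j\|_\infty=o(\eta_j)$. Suppose that $w_j=\Phi_{\xi_j}(u_j)-\xi_j\cdot x$ satisfies $|w_j|\le\eta_j$. Then a subsequence of $w_j/\eta_j$ converges uniformly in $Q_{1/2}$ to a solution of $\cL_{a_\infty,\xi}w=0$.
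\end{lem}

\begin{proof}
Let $d(z)=1-|z|$ and
\[
J_j=\sup\Big\{\min\{\osc_{Q_r(z)}w_j,\ r\}\sqrt{d(z)/r}\ :\ z\in Q_1,\ 0<r\le d(z)\Big\}\le1 .
\]
It suffices to prove $J_j\le C\eta_j$. Indeed, then $\osc_{Q_r(z)}w_j\le2C\eta_j\sqrt r$ for $z\in Q_{1/2}$ and $4C^2\eta_j^2<r\le\frac12$. This gives a uniformly convergent subsequence, and Lemma \ref{lem-L} applies.

Suppose $J_j/\eta_j\to\infty$ along a subsequence. Choose $z_j,r_j$ realizing at least half of the supremum. Write $d_j=d(z_j)$ and $\rho_jr_j=\min\{\osc_{Q_{r_j}(z_j)}w_j,r_j\}$, so that $\rho_j\le1$. Then
\[
J_j/2\le\rho_j\sqrt{r_jd_j}\le\min\big\{\rho_j,\ 2\eta_j\sqrt{d_j/r_j}\big\}.
\]
Hence $\rho_j/\eta_j\to\infty$ and $R_j=d_j/(2r_j)\to\infty$. Zoom at $z_j$ with radius $r_j$. The new deviation satisfies $\tilde w_j(0)=0$ and $\osc_{Q_1}\tilde w_j\ge\rho_j$. By the definition of $J_j$ we have $\min\{\osc_{Q_s(z)}\tilde w_j,s\}\le3\rho_j\sqrt s$ for $z\in Q_{R_j}$ and $s\le R_j$. Consequently
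\begin{equation}\label{hol}
\osc_{Q_s(z)}\tilde w_j\le3\rho_j\sqrt s\qquad\text{for }z\in Q_{R_j},\quad9\rho_j^2<s\le R_j .
\end{equation}
We may assume $\rho_j\to\rho$.

If $\rho=0$, then by \eqref{hol} a subsequence of $\tilde w_j/\rho_j$ converges locally uniformly in $\{t\le0\}$ to a nonconstant $w$ with $|w|\le3|z|^{1/2}$. By Lemma \ref{lem-L}, with $\rho_j$ in place of $\eta_j$, we have $\cL_{a_\infty,\xi}w=0$. This contradicts Liouville's theorem for the heat equation.

If $\rho>0$, then $|\tilde w_j|\le C(1+|z|^{1/2})$, and so $|\tilde u_j|\le C(1+|z|)$. By Proposition \ref{prop-comp} and \eqref{Phi}, a subsequence of $\tilde w_j$ converges locally uniformly to a linear function of $x$. The growth bound forces this function to vanish, contrary to $\osc_{Q_1}\tilde w_j\ge\rho_j$.
\end{proof}

\begin{lem}\label{lem-imp}
There are $\theta\in(0,\frac14)$, $\delta_*>0$ and $C_*$, depending only on $n,p,\Lambda$, with the following property. Let $u$ be a tame solution in $Q_1$ of an equation of size at most $\delta_*$, with $u(0)=0$. Suppose $\frac12\le|\xi|\le2$, $\eta\le\delta_*$, $\omega(1)+\|f\|_\infty\le\delta_*\eta$, and $|\Phi_\xi(u)-\xi\cdot x|\le\eta$ in $Q_1$. Then there is $\xi'$ with
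\[
|\xi'-\xi|\le C_*\eta,\qquad|\Phi_{\xi'}(u)-\xi'\cdot x|\le\theta\eta/2\quad\text{in }Q_\theta .
\]
\end{lem}

\begin{proof}
A solution of $\cL_{a,\xi}w=0$ in $Q_{1/2}$ with $|w|\le1$ and $w(0)=0$ satisfies $|\na w(0)|\le C_*$ and $|w-\na w(0)\cdot x|\le C_*\theta^2$ in $Q_\theta$. Fix $\theta$ with $C_*\theta\le\frac14$. If no $\delta_*$ works, we get a sequence of counterexamples to which Lemma \ref{lem-H} applies. Let $w$ be the limit, and put $\xi_j'=\xi_j+\eta_j\na w(0)$. By \eqref{Phi}, $\Phi_{\xi_j'}(u_j)-\Phi_{\xi_j}(u_j)=o(\eta_j)$. So the conclusion holds for large $j$, a contradiction.
\end{proof}

\subsection{Linear growth}

\begin{prop}\label{prop-growth}
There is $\delta_0=\delta_0(n,p,\Lambda)\in(0,1)$ with the following property. If $u$ is a tame solution in $Q_1$ of an equation of size at most $\delta_0$, $u(0)=0$ and $|u|\le\delta_0$, then $|u(z)|\le2|z|$ in $Q_1$.
\end{prop}

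\begin{proof}
Otherwise there are counterexamples $u_j$ for $\delta_0=1/j$. Let $r_j$ be the largest $r\le1$ with $\sup_{Q_r}|u_j|\ge r$. Then $0<r_j\le1/j$. The zooms $v_j(z)=u_j(r_jz)/r_j$ satisfy
\begin{equation}\label{out}
\sup_{Q_1}|v_j|=1,\qquad\sup_{Q_s}|v_j|\le s\quad\text{for }1\le s\le1/r_j .
\end{equation}
By Proposition \ref{prop-comp}, a subsequence converges to $\xi_0\cdot x$, and $|\xi_0|=1$.

Fix a large $j$, and let $\omega,f,\Phi_\xi$ refer to the equation of $v=v_j$. Put
\[
\tau_i=\frac{\omega(\theta^i)+\theta^i\|f\|_\infty}{\delta_*},\qquad\eta_0=\sup_{Q_1}|\Phi_{\xi_0}(v)-\xi_0\cdot x|+\tau_0,\qquad\eta_{i+1}=\frac{\eta_i}2+\tau_{i+1}.
\]
By the definition of size, $\sum_i\eta_i\le2(\eta_0+\sum_i\tau_i)\to0$ as $j\to\infty$. We may thus assume $\sum_i\eta_i\le\min\{\delta_*,1/(4C_*),\theta/4\}$. Apply Lemma \ref{lem-imp} successively to the zooms of $v$ with radii $\theta^i$. We obtain $\xi_i$ with $|\xi_i-\xi_0|\le\frac14$ and
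\[
|\Phi_{\xi_i}(v)-\xi_i\cdot x|\le\eta_i\theta^i\quad\text{in }Q_{\theta^i}.
\]
For $\theta^{i+1}\le|z|<\theta^i$ this gives $|\Phi_{\xi_i}(v(z))|\le\frac32|z|$, so $|v(z)|\le2|z|$ by \eqref{Phi}. Together with \eqref{out}, this shows that $u_j$ is not a counterexample.
\end{proof}

\section{Lipschitz continuity: Proof of Theorem \ref{thm-A}}\label{sec:A}

We remove the tameness assumption by a downward induction on the slope. Assume $K>0$ and put $H=K/\delta_0$. For $\lambda>0$ let
\[
D_\lambda(z)=\max\{\lambda|x|,\lambda^{p/2}|t|^{1/2}\},\qquad\rho(\lambda)=H\max\{\lambda^{-1},\lambda^{-p/2}\}.
\]
Consider the rescaling \eqref{scale} with $\ell=H/\lambda$, so that $T=H^2\lambda^{-p}$. It maps $Q_1$ into $Q_{\rho(\lambda)}(z_0)$, the new distance is $D_\lambda/H$, and $|\tilde u|\le\delta_0$. By \eqref{data} the new size is at most
\[
\lambda^{-p}\|\gamma\|_{L^1}+\sum_{k\ge0}\omega(2^{-k}\rho(\lambda))+H\lambda^{-p}\|f\|_\infty .
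\]
Let $\lambda_0=C(\|\gamma\|_{L^1}^{1/p}+K+K^{2/p}+(K\|f\|_\infty)^{1/p})$ and $\lambda_i=2^i\lambda_0$. If $C=C(n,p,\Lambda,\omega)$ is large, the size is at most $\delta_0$ for all $\lambda\ge\lambda_0$, and $\sum_i\rho(\lambda_i)\le\frac14$. Put $R_i=\frac12+\sum_{l<i}\rho(\lambda_l)$. We claim that
\begin{equation}\label{ind}
|u(z)-u(z')|\le2D_{\lambda_i}(z-z')\quad\text{in }Q_{R_i},\qquad i\ge0.
\end{equation}

Suppose that, for some $i$,
\begin{equation}\label{tame}
|u(z)-u(z')|\le2^{p+1}D_{\lambda_i}(z-z')+\lambda_i^p/\|\gamma\|_\infty\quad\text{in }Q_{R_{i+1}}.
\end{equation}
By \eqref{data}, the rescaling with $\lambda=\lambda_i$ at any point of $Q_{R_i}$ is then tame in $Q_1$. Take $z,z'\in Q_{R_i}$ with $t'\le t$. If $D_{\lambda_i}(z-z')<H$, then \eqref{ind} follows from Proposition \ref{prop-growth} applied to the rescaling at $z$. Otherwise it follows from $K\le H$. Thus \eqref{tame} implies \eqref{ind} for the same $i$.

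For large $i$, \eqref{tame} is trivial because $\lambda_i^p\ge K\|\gamma\|_\infty$. Moreover, \eqref{ind} for $i+1$ implies \eqref{tame} for $i$, since $D_{2\lambda}\le2^pD_\lambda$. Hence \eqref{ind} holds for all $i$. The case $i=0$ is the theorem, with $\lambda=4\lambda_0$. \qed

\section{Necessity of the Dini condition: Proof of Theorem \ref{thm-B}}\label{sec:B}

We first construct a sharp interface solution whose two slopes tend to infinity at the origin. Then we show that it is a limit of \eqref{Pe}.

Here $a=I$ and $\cA(q)=|\zeta(q)|^{p-2}(q',-(1+|q'|^2)/q_n)$. By \eqref{hod}, the equation $V_t=\Delta_pV$ becomes
\begin{equation}\label{heq}
h_t=\sum_{i,l}\cA_{il}(\na h)h_{il},\qquad(\cA_{il})=D_q\cA .
\end{equation}
Its linearization at $y_n/\lambda$ is
\begin{equation}\label{hlin}
v_t=\lambda^{p-2}\Delta_{y'}v+(p-1)\lambda^pv_{nn}.
\end{equation}
A \emph{pair} $h=(h^+,h^-)$ consists of smooth functions on $\{\pm y_n\ge0,\ t\le0\}$ which agree on $\{y_n=0\}$. For $s,S\ge1$ put
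\[
\lambda_-(s)=s,\qquad\lambda_+(s)=(s^p+1)^{1/p}\le2s,\qquad\mathcal N_S=\{q:|q|\le2,\ q_n\ge1/(4S)\}.
\]
We use the parabolic H\"older norms of orders $\frac12$ and $\frac52$ on $\{\pm y_n\ge0\}\times[-1,0]$, taking the maximum over both signs. Set
\[
[h]_*=\Lip(\na h)+\|D^2h\|_{C^{1/2}},\qquad\|k\|_*=\big\|e^{\sqrt{1+|y|^2}}k\big\|_{C^{5/2}}.
\]

\subsection{Raising both slopes}

\begin{lem}\label{lem-step}
For every $S\ge1$ there is $\tau=\tau(S)\in(0,1/(4S)]$ with the following property. Let $1\le s\le S$, and let $h$ be a pair solving \eqref{heq} with $\na h^\pm\in\mathcal N_S$, $\na h^\pm(0)=e_n/\lambda_\pm(s)$ and $[h]_*\le\tau$. For each $0\le\eta\le\tau^2$ there is a pair $k$, vanishing for $t\le-1$, such that $h+k$ solves \eqref{heq} and
\[
\na(h+k)^\pm(0)=e_n/\lambda_\pm(s+\eta),\qquad\|k\|_*\le\eta/\tau .
\]
\end{lem}

\begin{proof}
Constants depend on $n,p,S$. For $g\in C_0^\infty(\R^{n-1}\times(-1,0))$, let $v^\pm$ be the bounded solution of \eqref{hlin} in $\{\pm y_n>0\}$ with $\lambda=\lambda_\pm(s)$, boundary values $g$, and zero values at $t=-1$. By the Poisson formula for a half space, $v^\pm$ and its derivatives have Gaussian decay in $y$, and
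\[
v_n^\pm(0)=\pm c_\pm\iint g\,K_\pm\,dy'dt,\qquad K_\pm=|t|^{-1-n/2}\exp\Big(-\frac{|y'|^2}{4\lambda_\pm^{p-2}|t|}\Big),
\]
with $c_\pm>0$. Because $n\ge2$ and $p\ne2$, the kernels $K_+$ and $K_-$ are linearly independent on every open set. Take for $g$ a fixed nonnegative bump function times a linear combination of $K_\pm$. Inverting the Gram matrix, we can prescribe $(v_n^+(0),v_n^-(0))=\mu$ for any $\mu\in\R^2$. The resulting $v$ is linear in $\mu$, with bounds uniform in $s\in[1,S]$.

We look for $k=v+e$, where $e$ vanishes for $t=-1$ and for $y_n=0$. With summation over $i,l$, the equation for $h+k$ reads
\[
e_t-\cA_{il}(\na h)e_{il}=[\cA_{il}(\na h)-\cA_{il}(\na h(0))]v_{il}+[\cA_{il}(\na h+\na k)-\cA_{il}(\na h)](h+k)_{il}.
\]
The right hand side vanishes at $t=-1$. For $\|e\|_*\le|\mu|$ and small $\mu$, its $C^{1/2}$ norm with the weight $e^{\sqrt{1+|y|^2}}$ is at most $C(\tau+|\mu|)|\mu|$. Its Lipschitz constant with respect to $e$ is at most $C(\tau+|\mu|)$.

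The Schauder theory for the Cauchy--Dirichlet problem \cite[Chapter IV, Theorem 5.2]{LSU} inverts the operator on the left from $C^{1/2}$ to $C^{5/2}$. It does so with the weight as well, since conjugation only adds lower order terms with bounded H\"older coefficients. For small $\tau$ and $\mu$, the contraction principle gives a solution $e$, continuous in $\mu$, with $\|e\|_*\le C(\tau+|\mu|)|\mu|$. By uniqueness $k=0$ for $t$ near $-1$, and by local Schauder estimates $k$ is smooth.

The continuous map $\mu\mapsto(k_n^+(0),k_n^-(0))$ differs from the identity by at most $|\mu|/2$. By Brouwer's theorem it takes the value $(1/\lambda_\pm(s+\eta)-1/\lambda_\pm(s))_\pm$ at some $\mu$ with $|\mu|\le C\eta$. Then $\|k\|_*\le C\eta\le\eta/\tau$. Finally $\na'k^\pm(0)=0$, because $g$ vanishes near $t=0$.
\end{proof}

\subsection{The sharp interface solution}
Let $r_i=2^{-i}$ and $\omega_i=\nu\omega(r_i)$, where $\nu>0$ is small. Put $\alpha_i=\omega_i-\omega_{i-1}/2$. Since $\omega$ is concave and not Dini,
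\begin{equation}\label{alpha}
0\le\alpha_i\le\omega_i,\qquad\sum_{l=0}^i\frac{\alpha_l}{r_l}\le\frac{\omega_i}{r_i},\qquad\sum_{i\ge0}\alpha_i=\infty .
\end{equation}
For a pair $h$ let $J[h]=|\zeta(\na h^+)|^p-|\zeta(\na h^-)|^p$ on $\{y_n=0\}$. This is the jump of $|\na V|^p$ across the interface.

We start with $s_0=1$ and $h_0^\pm=y_n/\lambda_\pm(1)$. We construct numbers $s_i$, nondecreasing in $i$, and pairs
\[
h_{i+1}(z)=h_i(z)+r_ik_i(r_i^{-1}z)
\]
which solve \eqref{heq} and satisfy $\na h_i^\pm(0)=e_n/\lambda_\pm(s_i)$. Here $k_i$ vanishes for $t\le-1$ and, with $J_i=J[h_{i+1}]-J[h_i]$,
\begin{equation}\label{ki}
\|k_i\|_*\le\alpha_i,\qquad J_i(0)=0,\qquad\Lip J_i\le\alpha_i/r_i,\qquad|J_i(z)|\le\alpha_ie^{-|z|/r_i}.
\end{equation}

Suppose $h_0,\dots,h_i$ have been constructed. By \eqref{alpha} and \eqref{ki}, there is $C_0=C_0(n)\ge1$ such that $\tilde h_i(z)=h_i(r_iz)/r_i$ satisfies $[\tilde h_i]_*\le C_0\omega_i$. Given $z$, let $l$ be the largest index in $\{0,\dots,i\}$ with $|z|\le r_l$, or $l=0$ if there is none. Then $|\na h_l^\pm(z)-\na h_l^\pm(0)|\le C\omega_l$. The later terms contribute at most $C\sum_{l\le j<i}\alpha_je^{-|z|/r_j}\le C\omega_l$. Enlarging $C_0$, we get
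\begin{equation}\label{range}
|\na h_i^\pm(z)-e_n/\lambda_\pm(s_l)|\le C_0\omega_l .
\end{equation}
We shall maintain the inequality $C_0\omega_l\le1/(4s_l)$, which holds for $l=0$ if $\nu$ is small. Then \eqref{range} gives $\na h_i^\pm\in\mathcal N_S$, where $S=\lfloor s_i\rfloor+2$.

If $C_0\omega_i>\tau(S)$, put $k_i=0$ and $s_{i+1}=s_i$. Otherwise apply Lemma \ref{lem-step} to $\tilde h_i$ with $\eta=\tau(S)\alpha_i/C_1(S)$, and put $s_{i+1}=s_i+\eta\le S$. We have $J_i(0)=0$ because $\lambda_+^p-\lambda_-^p\equiv1$. Since $|\zeta|^p$ is smooth near $\mathcal N_S$, the other bounds in \eqref{ki} hold if $C_1(S)\ge1$ is large enough. In both cases $C_0\omega_{i+1}\le1/(4s_{i+1})$, and the induction continues.

If $s_i$ were bounded, the second case would occur for all large $i$, and $s_{i+1}-s_i$ would be at least a fixed multiple of $\alpha_i$. This contradicts \eqref{alpha}. Hence $s_i\to\infty$.

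The pairs $h_i$ converge uniformly, and their gradients converge locally uniformly away from the origin. Call the limit $h$. On $\{t\le-r_i^2\}$ it coincides with $h_i$. By \eqref{range}, $h_n>0$ away from the origin, and $h-h_0$ is bounded. So $h$ is the hodograph transform of a continuous function $u$. Again by \eqref{range}, $h_n^\pm(0,-r_l^2)\le2/s_l$. Since $u_n=1/h_n$ and $h(0)=0$, the gradient of $u$ is unbounded in every $Q_r$.

Let $J=1+\sum_iJ_i$, and let $d=|z-z'|$. By \eqref{alpha} and the concavity of $\omega$,
\[
\sum_{r_i\ge d}|J_i(z)-J_i(z')|\le d\sum_{r_i\ge d}\alpha_i/r_i\le\nu\omega(d).
\]
At every point $z$, \eqref{ki} gives
\[
\sum_{r_i<d}|J_i(z)|\le\nu\omega(d)\sum_i\min\{|z|/r_i,\ e^{-|z|/r_i}\}\le C\nu\omega(d).
\]
So $J$ has modulus $C\nu\omega$, and $J(0)=1$. For small $\nu$ the function
\[
c(x,t)=\frac{p-1}{pM}J(x',t)
\]
is positive and has modulus $\omega$.

\subsection{The reaction layer}
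By (F3), let $\ue$ solve $\Delta_p\ue-\ue_t=c\beta_\e(\ue)$ in $Q_1$ with $\ue=u$ on $\p_pQ_1$. Comparison with constants shows that the $\ue$ are uniformly bounded. Fix $t_0\in(-1,0)$. It remains to prove that $\ue\to u$ uniformly in $B_1\times[-1,t_0]$.

For $t\le t_0$, $h$ is a smooth pair. We work on a large bounded set of $(y,t)$. The symbol $O(\cdot)$ below includes the derivatives in $(y',t)$ of any fixed order, with constants independent of $\e$. Put $\kappa(q')=\frac{p-1}p(1+|q'|^2)^{p/2}$. If $V$ has hodograph transform $g$, then isolating $g_{nn}$ in \eqref{hod} gives
\[
\Delta_pV-V_t-c\beta_\e(V)=\kappa(\na'g)\,\mathcal R[g],\qquad\mathcal R[g]=\p_n(g_n^{-p})-\frac{c\beta_\e(y_n)}{\kappa(\na'g)}+\mathcal E(g_t,\na g,\na\na'g),
\]
where $\mathcal E$ is smooth for $g_n>0$. Let $\kappa_0=\kappa(\na'h(y',0,t))$. By the choice of $c$, the jump of $h_n^{-p}$ across $\{y_n=0\}$ is $cM/\kappa_0$.

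Define $g$ and $\hat g$ to be continuous, equal to $h$ for $y_n\le0$, and such that for $y_n>0$
\[
g_n^{-p}=h_n^{-p}-\frac c{\kappa_0}\int_{y_n}^\infty\beta_\e,\qquad\hat g_n^{-p}=g_n^{-p}-\int_0^{y_n}\mathcal R[g] .
\]
For small $\e$ the first right hand side is bounded below by a positive constant, and $g_n$ is continuous across $\{y_n=0\}$. We have $g-h=O(\e)$, and $g_n=h_n$ for $y_n\ge\e$. In the layer $0<y_n<\e$ we have $\kappa(\na'g)-\kappa_0=O(\e)$. Hence $\mathcal R[g]=O(1)$ in the layer and $\mathcal R[g]=O(\e)$ outside it.

It follows that $\hat g$ is well defined, $\hat g_n-g_n=O(\e)$ and $\hat g-g=O(\e)$. In the layer, $\hat g-g=O(\e^2)$. Since $\p_n(\hat g_n^{-p})=\p_n(g_n^{-p})-\mathcal R[g]$, we conclude that $\mathcal R[\hat g]=O(\e)$ everywhere.

Let $V$ be the function with hodograph transform $\hat g$. Then $|V-u|\le C\e$, $V_n\ge1/C$ and $|\Delta_pV-V_t-c\beta_\e(V)|\le C\e$. The rate $c$ does not depend on $x_n$. So for a large constant $C'$ the functions
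\[
V\big(x\pm C'\e(t+2)e_n,\ t\big)
\]
are a supersolution and a subsolution in $B_1\times(-1,t_0]$, lying strictly above and below $u$, respectively. By (F5), $|\ue-u|\le C\e$ in $B_1\times[-1,t_0]$. This completes the proof of Theorem \ref{thm-B}. \qed

\end{document}
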